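\documentclass{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\Val}{\mathit{Val}}
\newcommand{\calz}{\mathcal{Z}}
\newcommand{\calu}{\mathcal{U}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Risk}{\mathrm{Risk}}
\newcommand{\Ldim}{\mathrm{Ldim}}
\newcommand{\Lind}{L^{\mathit{ind}}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{On the equivalence between Differential Privacy and individual min-entropy leakage}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Differential privacy requires that no record have much influence on the distribution of an answer. Quantitative information flow measures how much the answer helps an adversary to guess a secret. Alvim, Andr\'es, Chatzikokolakis and Palamidessi proved that pure differential privacy bounds the min-entropy leakage about each individual. For a given mechanism the converse is false.

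We show that the converse holds for what can be computed. If a mechanism on $n$ records leaks $O(1)$ bits about each individual, then an $(\epsilon,\delta)$-differentially private mechanism on $O(n\log(1/\delta)/\epsilon)$ records reproduces its output distribution on i.i.d.\ data, up to an arbitrarily small constant in total variation. The bound is optimal and does not depend on the size of any domain. In the other direction, every $(1,\delta)$-private mechanism with $\delta\ll1/n$ can be reproduced on $O(n)$ records with one bit of individual leakage.

We derive three consequences. Every lower bound for approximate differential privacy on a statistical task is witnessed by a tracing attack, up to a factor $\log(1/\delta)/\epsilon$. The parameter $\delta$ can be reduced at a cost linear in $n$, where the known general method is quadratic. Finally, by designing a learner that leaks one bit, we show that every class of Littlestone dimension $d$ is privately learnable from $\tilde O(d)$ examples. This is optimal in $d$ up to a logarithm, and the best earlier bound known to us is $\tilde O(d^5)$.
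\end{abstract}

\section{Introduction}

Consider a survey in which each participant reports either nothing or the name of a rare disease. The curator announces a disease if it is the only one reported and it is reported at least twice. An adversary who knows all the reports but one can narrow the announcement down to two possibilities. Hence he learns at most one bit about the remaining participant, however many diseases there are. On the other hand, withdrawing a single report may change the announcement with certainty.

The second observation says that the curator violates \emph{differential privacy} \cite{DMNS,DKMMN}. This notion allows one record to change the probability of an event only by a factor $e^\epsilon$, plus a negligible term $\delta$. In our survey the violation can be repaired by waiting for about $\log(1/\delta)/\epsilon$ reports instead of two, which takes a proportionally larger survey.

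The first observation belongs to \emph{quantitative information flow}. There a mechanism is a channel, and its min-entropy leakage is the logarithm of the factor by which the output increases the probability of guessing a secret in one try \cite{Smith}.

Alvim, Andr\'es, Chatzikokolakis and Palamidessi \cite{AACP} related the two theories. They gave tight bounds on the leakage of an $\epsilon$-differentially private mechanism, both about the whole database and about one individual, and they found mechanisms of optimal utility for queries with enough symmetry. Their results lead from privacy to leakage. They do not tell us whether a curator who only has to limit the leakage can do more with the data than one who has to guarantee differential privacy. We address the following questions:
\begin{enumerate}
\item Can a mechanism with small individual leakage be replaced by a differentially private one with the same utility, and how much more data does it take?
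\item Is there a replacement in the opposite direction when $\delta>0$, where the bounds of \cite{AACP} do not apply?
\item When a task cannot be solved privately, is there always a guessing attack that explains why?
\item Does reasoning about leakage lead to better private mechanisms?
\end{enumerate}
All four answers are positive, and the survey above turns out to be the worst case for the first question. More precisely:
\begin{itemize}
\item We transform an arbitrary mechanism into a differentially private one. The change in its output distribution is essentially bounded by the probability that an adversary, who knows the values of all candidates, names one participant in one try (Theorem~\ref{thm:main}).
\item We deduce that one bit of individual leakage and $(\epsilon,\delta)$-differential privacy require the same number of records for every statistical task, up to a factor $O(\log(1/\delta)/\epsilon)$ that cannot be improved (Theorem~\ref{thm:equiv}). With Shannon entropy in place of min-entropy the statement is false.
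\item We reduce $\delta$ from a small multiple of $1/n$ to any desired value with a number of records linear in $n$ (Theorem~\ref{thm:delta}). The reduction of Bun et al.\ \cite{BGH} needs roughly $n^2$.
\item We show that tracing attacks are a complete method for proving lower bounds, up to the same factor (Theorem~\ref{thm:trace}).
\item We learn any class of Littlestone dimension $d$ privately from $\tilde O(d)$ examples (Theorem~\ref{thm:learn}), improving the bounds $\tilde O(d^6)$ of \cite{GGKM} and $\tilde O(d^5)$ of \cite{Lyu}.
\end{itemize}
As in \cite{AACP}, all domains are finite, but their sizes do not enter the results above. Our constructions are information-theoretic, and we make no claim about their running time.

\section{Preliminaries}

\subsection{Databases, differential privacy and tasks}

Let $\Val$ be the set of values of a record, one of which may stand for absence, and let $\calz$ be the set of answers. A \emph{mechanism on $n$ records} is a channel matrix $A(z|x)$, with $x\in\Val^n$ and $z\in\calz$. We write $A(x)$ for the row $x$, and $A(E|x)$ for the probability of $E\subseteq\calz$. Two databases are \emph{adjacent} if they differ in one record. We write $[n]=\{1,\dots,n\}$, and $x_{-i}$ for $x$ without its $i$-th record.

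\begin{definition}[\cite{DMNS,DKMMN}]
A mechanism $A$ satisfies $(\epsilon,\delta)$-differential privacy, or $(\epsilon,\delta)$-d.p., if $A(E|x)\le e^\epsilon A(E|x')+\delta$ for all adjacent $x,x'$ and all $E\subseteq\calz$.
\end{definition}
By integrating over level sets, the definition gives, for every $f:\calz\to[0,c]$,
\begin{equation}\label{eq:dpf}
\sum_z A(z|x)f(z)\le e^\epsilon\sum_z A(z|x')f(z)+c\,\delta .
\end{equation}

For a distribution $D$ on $\Val$, let $A(D)$ be the distribution of the answer when the records are drawn independently from $D$. A \emph{statistical task} is a family of distributions $D$, each with a set $G(D)\subseteq\calz$ of acceptable answers. The \emph{failure probability} of $A$ is the supremum over $D$ of the probability that $A(D)$ falls outside $G(D)$. Estimation, testing and learning problems have this form.

We compare mechanisms by the total variation distance $\TV$. If $\TV(K(D),A(D))\le\gamma$, then the expected gains of $K$ and $A$ on $D$ differ by at most $\gamma$ for every gain function with values in $[0,1]$. Some of our mechanisms may return a failure symbol $\bot$. Replacing it with a fixed answer harms none of our bounds.

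\subsection{Min-entropy leakage}

The min-entropy leakage of a channel is largest at the uniform prior, where it equals the logarithm of the sum of the column maxima \cite{BCP}. The leakage of $A$ about the whole database, and its leakage about an individual whose companions are known, are therefore
\[
L(A)=\log_2\sum_z\max_x A(z|x),\qquad
\Lind(A)=\max_{i,\,x_{-i}}\ \log_2\sum_z\max_{v\in\Val}A(z|x_{-i},v).
\]
The bounds of \cite{AACP} imply that an $(\epsilon,0)$-d.p.\ mechanism has $\Lind(A)\le\epsilon\log_2e$ and $L(A)\le n\epsilon\log_2e$.

\section{Guessing a participant}

In this section we introduce two attacks and compare them with each other, with leakage and with privacy.

Fix a mechanism $A$ on $n\ge1$ records and a database $x\in\Val^N$, with $N\ge n$. Draw a uniformly random sequence $S=(S_1,\dots,S_n)$ of distinct elements of $[N]$, the \emph{participants}, and draw $Z$ from $A(x_S)$. We also regard $S$ as a set. Let $\bar A(x)$ be the distribution of $Z$. If the records of $x$ are drawn independently from $D$, then the average of $\bar A(x)$ is $A(D)$. For $I\subseteq[N]$ define
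\[
p_z(I)=\Pr[S\subseteq I,\ Z=z].
\]
The function $p_z$ is increasing, and $p_z(I)$ depends on $x$ only through $x_I$. Moreover $p_z([N])=\bar A(z|x)$.

In the first attack the adversary knows $x$, sees $Z$, and has one try to name a participant. We help him by showing him a \emph{lineup} $\Lambda$ of $m$ individuals, made of the participants and of $m-n$ uniformly random \emph{decoys}.

\begin{definition}
Let $n\le m\le N$. For $y\in\Val^m$ let $V(A,y)=\sum_z\max_{j\in[m]}\Pr[j\in S,\ Z=z]$, where the participants are drawn from $y$. The \emph{lineup vulnerability} is $V_m(A,x)=\E\,V(A,x_\Lambda)$, where $\Lambda$ is a uniformly random $m$-subset of $[N]$.
\end{definition}
Thus $V_m(A,x)$ is the best probability of naming a participant given $x$, $\Lambda$ and $Z$. Its average over $x\sim D^N$ does not depend on $N$, and we denote it by $V_m(A,D)$.

In the second attack there is no lineup. The adversary names a list $R$ of at most $r$ individuals, and pays $e^{\kappa|R|}$ if the list contains no participant.

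\begin{definition}
For $\kappa\ge0$ and an integer $r\ge1$, the Bayes risk of the list attack is
\[
\Risk_{\kappa,r}(A,x)=\sum_z\ \min_{|R|\le r}\ e^{\kappa|R|}\,p_z([N]\setminus R).
\]
\end{definition}
The empty list shows that the risk is at most $1$. The next lemma says that $r$ tries are worth little more than one, provided that the database is much larger than $r$ lineups.

\begin{lemma}\label{lem:tries}
$\Risk_{\kappa,r}(A,x)\ge 1-V_m(A,x)-rm/N$.
\end{lemma}
\begin{proof}
The risk increases with $\kappa$, so let $\kappa=0$. Let $R(z)$ be an optimal list, so that $R(Z)$ meets $S$ with probability $1-\Risk_{0,r}(A,x)$. Given $S$, the decoys are independent of $Z$, and each non-participant is a decoy with probability at most $m/N$. Hence $R(Z)$ contains a decoy with probability at most $rm/N$. In the lineup attack, name any element of $R(Z)\cap\Lambda$ if there is one. This succeeds whenever $R(Z)$ meets $S$ and contains no decoy. \qed
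\end{proof}

Both small leakage and weak privacy protect against the lineup attack.

\begin{lemma}\label{lem:vuln}
For every $x$:
\begin{itemize}
\item[(a)] if $\Lind(A)\le b$, then $V_m(A,x)\le 2^bn/(m-n+1)$;
\item[(b)] if $A$ is $(1,\delta_0)$-d.p., then $V_m(A,x)\le en/(m-n+1)+n\delta_0$.
\end{itemize}
\end{lemma}
\begin{proof}
Fix $y\in\Val^m$ and a guess $\tau:\calz\to[m]$. Its probability of success is $\sum_{i=1}^n\Pr[\tau(Z)=S_i]$. Fix $i$ and condition on the other participants. Then $S_i$ is uniform on a set $U$ of size $m-n+1$. Let $A_v$ be the distribution of the answer when the $i$-th record has value $v$. The conditional probability that $\tau(Z)=S_i$ is
\[
\frac1{|U|}\sum_{j\in U}A_{y_j}(\tau^{-1}(j)).
\]
The sets $\tau^{-1}(j)$ are disjoint. In case (a) the sum is at most $\sum_z\max_vA_v(z)\le2^b$. In case (b), comparing every $A_{y_j}$ with one fixed $A_v$, it is at most $e+|U|\delta_0$. \qed
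\end{proof}

When $\delta_0$ is much smaller than $1/n$, a direct analysis of the list attack gives more.

\begin{lemma}\label{lem:list}
Let $A$ be $(1,\delta_0)$-d.p., let $N\ge n+2r$, and put $t=en/(N-n-r)$. If $\kappa\ge t$, then $\Risk_{\kappa,r}(A,x)\ge1-2n\delta_0e^{tr}$ for every $x$.
\end{lemma}
\begin{proof}
For $1\le j\le s\le r$ define
\[
\varphi_s(j)=\frac{\sum_{l=j}^s\binom sl t^l}{j\binom sj t^j},
\]
and let $\varphi_s(j)=0$ for all other $j$, and for $s=0$. Since $\binom sl\le\binom sj\binom{s-j}{l-j}$, we have $0\le\varphi_s\le e^{tr}$. From $(j+1)\binom s{j+1}=(s-j)\binom sj$ we obtain, for $0\le j\le s$,
\begin{equation}\label{eq:stein}
j\,\varphi_s(j)-t(s-j)\,\varphi_s(j+1)=1-(1+t)^s\,\mathbf 1[j=0].
\end{equation}

Let $R=R(Z)$ be an optimal list, and write $J=|R\cap S|$ and $\varphi=\varphi_{|R|}$. Consider a possible sequence of participants $\sigma$, a position $i\in[n]$ and an individual $k\notin\sigma$. Let $\sigma'$ be $\sigma$ with $\sigma_i$ replaced by $k$. Apply (\ref{eq:dpf}) to $x_\sigma$, $x_{\sigma'}$ and
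\[
f(z)=\mathbf 1[\sigma_i\in R(z),\ k\notin R(z)]\ \varphi_{|R(z)|}(|R(z)\cap\sigma|).
\]
Then sum over $i$ and $k$, and average over $\sigma$. The map $(\sigma,i,k)\mapsto(\sigma',i,\sigma_i)$ is a bijection of the triples, and $|R(z)\cap\sigma|=|R(z)\cap\sigma'|+1$ whenever $f(z)\neq0$. Therefore
\[
\E\big[J(N-n-|R|+J)\varphi(J)\big]\le e\,\E\big[(n-J)(|R|-J)\varphi(J+1)\big]+n(N-n)\delta_0e^{tr}.
\]
Bound $N-n-|R|+J$ from below by $N-n-r$, and $n-J$ from above by $n$. Dividing by $N-n-r\ge(N-n)/2$ gives
\[
\E\big[J\varphi(J)-t(|R|-J)\varphi(J+1)\big]\le2n\delta_0e^{tr}.
\]
By (\ref{eq:stein}) the left side is $1-\E\big[(1+t)^{|R|}\mathbf 1[J=0]\big]$. As $1+t\le e^\kappa$, this is at least $1-\Risk_{\kappa,r}(A,x)$. \qed
\end{proof}

\section{Deriving differential privacy from a bound on vulnerability}

We now transform the matrix $\bar A$ into a differentially private one, working column by column. The entry $p_z([N])$ can only decrease when individuals are removed, but it may do so abruptly. In a first step we replace $p_z$ with a smaller function $F_z$ that has no abrupt drops. We then show that the mass that survives is at least the risk of the list attack. In a second step we normalize the rows.

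For the rest of the paper fix $\epsilon,\delta,\gamma\in(0,1]$, and let
\begin{equation}\label{eq:par}
\kappa=\frac\epsilon6,\qquad\theta=2\kappa\gamma\delta,\qquad r=\Big\lfloor\frac1\kappa\ln\frac2{\gamma\delta}\Big\rfloor .
\end{equation}
Define $F_z(\emptyset)=p_z(\emptyset)=0$ and, for nonempty $I\subseteq[N]$,
\begin{equation}\label{eq:rec}
F_z(I)=\min\Big\{p_z(I),\ \min_{i\in I}\big(e^{2\kappa}F_z(I\setminus\{i\})+\theta\,p_z(I)\big)\Big\}.
\end{equation}

\begin{lemma}\label{lem:smooth}
The number $F_z(I)$ depends on $x$ only through $x_I$, and lies between $0$ and $p_z(I)$. For every $j\in I$,
\[
F_z(I\setminus\{j\})\le F_z(I)\le e^{2\kappa}F_z(I\setminus\{j\})+\theta\,p_z(I).
\]
\end{lemma}
\begin{proof}
Only the inequality $F_z(I\setminus\{j\})\le F_z(I)$ is not immediate. We use induction on $|I|$, and compare $F_z(I\setminus\{j\})$ with each term of (\ref{eq:rec}). It is at most $p_z(I\setminus\{j\})\le p_z(I)$, and it is clearly at most the term with $i=j$. For $i\ne j$,
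\[
F_z(I\setminus\{j\})\le e^{2\kappa}F_z(I\setminus\{i,j\})+\theta\,p_z(I\setminus\{j\})\le e^{2\kappa}F_z(I\setminus\{i\})+\theta\,p_z(I),
\]
by the induction hypothesis and the monotonicity of $p_z$. \qed
\end{proof}

Let $M(x)=\sum_zF_z([N])\le1$ be the surviving mass.

\begin{lemma}\label{lem:mass}
$M(x)\ge\Risk_{\kappa,r}(A,x)$.
\end{lemma}
\begin{proof}
Fix $z$ and let $\rho=\min_{|R|\le r}e^{\kappa|R|}p_z([N]\setminus R)$. We show that $F_z([N])\ge\rho$. Following the minimizers in (\ref{eq:rec}), we find sets $[N]=I_0\supset I_1\supset\dots\supset I_j$, where $I_l$ omits $l$ individuals, such that
\[
F_z([N])=e^{2\kappa j}p_z(I_j)+\theta\sum_{l<j}e^{2\kappa l}p_z(I_l).
\]
If $j\le r$, the first term is at least $\rho$. If $j>r$, the terms with $l\le r$ contribute at least
\[
\theta\rho\sum_{l=0}^re^{\kappa l}=\theta\rho\,\frac{e^{\kappa(r+1)}-1}{e^\kappa-1}\ge\gamma\delta\Big(\frac2{\gamma\delta}-1\Big)\rho\ge\rho,
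\]
where we used $e^\kappa-1\le2\kappa$ and (\ref{eq:par}). \qed
\end{proof}

For the second step, define a mechanism $K$ on $N$ records by
\begin{equation}\label{eq:K}
K(z|x)=\frac{F_z([N])}{M(x)+\gamma},\qquad K(\bot|x)=\frac\gamma{M(x)+\gamma}.
\end{equation}

\begin{proposition}\label{prop:K}
For every $A$, the mechanism $K$ is $(\epsilon,\delta)$-d.p., and for every $x$,
\[
\TV(K(x),\bar A(x))\le1-\Risk_{\kappa,r}(A,x)+\gamma .
\]
\end{proposition}
\begin{proof}
For $E\subseteq\calz\cup\{\bot\}$, let $F(E|x)$ be the sum over $E$ of the numerators in (\ref{eq:K}). Let $x$ and $x'$ differ in record $i$. They have the same values $F_z([N]\setminus\{i\})$, and $\sum_zp_z([N])=1$. So Lemma~\ref{lem:smooth} gives
\[
F(E|x)\le e^{2\kappa}F(E|x')+\theta .
\]
Exchanging $x$ and $x'$, and taking for $E$ the set of all outputs, we get
\[
M(x')+\gamma\le(e^{2\kappa}+\theta/\gamma)(M(x)+\gamma)\le e^{4\kappa}(M(x)+\gamma).
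\]
Hence $K(E|x)\le e^{6\kappa}K(E|x')+\theta/\gamma\le e^\epsilon K(E|x')+\delta$.

Both $K(z|x)$ and $\bar A(z|x)$ are at least $F_z([N])/(1+\gamma)$. The two distributions therefore share a mass of at least $M(x)/(1+\gamma)\ge M(x)-\gamma$, and Lemma~\ref{lem:mass} completes the proof. \qed
\end{proof}

Combining Proposition~\ref{prop:K} with Lemma~\ref{lem:tries}, we arrive at our main theorem.

\begin{theorem}\label{thm:main}
Let $A$ be any mechanism on $n$ records, let $m\ge n$, and let
\[
N\ \ge\ \frac{6m}{\gamma\epsilon}\,\ln\frac2{\gamma\delta}.
\]
There is an $(\epsilon,\delta)$-d.p.\ mechanism $K$ on $N$ records such that, for every database $x$ and every distribution $D$,
\[
\TV(K(x),\bar A(x))\le V_m(A,x)+2\gamma,\qquad \TV(K(D),A(D))\le V_m(A,D)+2\gamma .
\]
\end{theorem}
\begin{proof}
We have $rm/N\le\gamma$, which gives the first inequality. The second follows by averaging over $x\sim D^N$. \qed
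\end{proof}

The privacy of $K$ holds for all databases, whatever $A$ does. To preserve the utility on a task, it is enough that $A$ resist one attack, on average, for the distributions of that task.

\section{Application to leakage}

We first describe a simple way of building mechanisms that leak at most one bit.

\begin{lemma}\label{lem:loo}
For each $i$, let $Q_i(\cdot|x_{-i})$ be a measure on $\calz$ of total mass at most $1$ that does not depend on $x_i$. Define $A(z|x)=\min_iQ_i(z|x_{-i})$, and give the remaining probability to $\bot$. Then $\Lind(A)\le1$.
\end{lemma}
\begin{proof}
We have $\max_vA(z|x_{-i},v)\le Q_i(z|x_{-i})$. So the column maxima add up to at most $1$ over $\calz$, and $\bot$ contributes at most $1$. \qed
\end{proof}

The next theorem answers questions (1) and (2).

\begin{theorem}\label{thm:equiv}
Let $A$ be a mechanism on $n$ records.
\begin{itemize}
\item[(a)] If $\Lind(A)\le b$, there is an $(\epsilon,\delta)$-d.p.\ mechanism $K$ on $O\big(\frac{2^bn}{\gamma^2\epsilon}\log\frac2{\gamma\delta}\big)$ records such that $\TV(K(x),\bar A(x))\le3\gamma$ for all $x$.
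\item[(b)] If $A$ is $(1,\delta_0)$-d.p.\ with $n\delta_0\le\gamma$, there is a mechanism $A'$ on $O(n/\gamma)$ records such that $\Lind(A')\le1$ and $\TV(A'(x),\bar A(x))\le2\gamma$ for all $x$.
\end{itemize}
\end{theorem}
\begin{proof}
(a) For $m=n+\lceil2^bn/\gamma\rceil$, Lemma~\ref{lem:vuln} gives $V_m(A,x)\le\gamma$. Apply Theorem~\ref{thm:main}.

(b) Take $N=m=n+\lceil en/\gamma\rceil$, and let $A'$ be given by Lemma~\ref{lem:loo} with $Q_i(z|x_{-i})=p_z([m]\setminus\{i\})$. Then $A'(z|x)=\bar A(z|x)-\max_i\Pr[i\in S,\ Z=z]$. So the distance between $A'(x)$ and $\bar A(x)$ is $V(A,x)$, which is at most $2\gamma$ by Lemma~\ref{lem:vuln}. \qed
\end{proof}

Given a task, let $n^{\mathit{leak}}_\beta$ be the least number of records with which a mechanism with $\Lind\le1$ fails with probability at most $\beta$. Define $n^{\epsilon,\delta}_\beta$ in the same way for $(\epsilon,\delta)$-d.p.\ mechanisms.

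\begin{corollary}
For every statistical task, with constants that depend only on $\gamma$,
\[
n^{\epsilon,\delta}_{\beta+3\gamma}=O\Big(n^{\mathit{leak}}_\beta\,\frac{\log(2/\delta)}\epsilon\Big),
\qquad\text{and}\qquad
n^{\mathit{leak}}_{\beta+2\gamma}=O\big(n^{\epsilon,\delta}_\beta\big)\ \text{ if }\ \delta\,n^{\epsilon,\delta}_\beta\le\gamma .
\]
\end{corollary}

Individual leakage thus corresponds to \emph{approximate} differential privacy. To recover the pure notion, it suffices to add the other quantity bounded in \cite{AACP}.

\begin{proposition}\label{prop:pure}
If $\Lind(A)\le b$ and $L(A)\le\ell$, then Theorem~\ref{thm:equiv}(a) holds with an $(\epsilon,0)$-d.p.\ mechanism on $O\big(\frac{2^bn}{\gamma^2\epsilon}(\ell+\log\frac2\gamma)\big)$ records.
\end{proposition}
\begin{proof}
The distribution $\mu(z)=2^{-L(A)}\max_yA(z|y)$ satisfies $p_z(I)\le2^\ell\mu(z)$. Take $\delta=2^{-\ell}$ in (\ref{eq:par}). Instead of (\ref{eq:K}), normalize the weights $F_z([N])+\gamma\mu(z)$. By Lemma~\ref{lem:smooth} such a weight is at most
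\[
e^{2\kappa}F_z([N]\setminus\{i\})+(1+2\kappa)\gamma\mu(z),
\]
hence at most $e^{2\kappa}$ times the weight of $z$ in any database that differs in record $i$. The normalized mechanism is therefore $(4\kappa,0)$-d.p. The total weight is still $M(x)+\gamma$, so the bound on the distance is unchanged. \qed
\end{proof}

The two parts of Theorem~\ref{thm:equiv} together turn a weakly private mechanism into a strongly private one. Lemma~\ref{lem:list} gives a sharper form of this reduction.

\begin{theorem}\label{thm:delta}
Let $A$ be a $(1,\delta_0)$-d.p.\ mechanism on $n$ records, with $0<n\delta_0\le\gamma/4$. There is an $(\epsilon,\delta)$-d.p.\ mechanism $K$ on
\[
N=O\bigg(\frac n\epsilon\Big(1+\frac{\log(2/(\gamma\delta))}{\log(\gamma/(n\delta_0))}\Big)+\frac1\epsilon\log\frac2{\gamma\delta}\bigg)
\]
records such that $\TV(K(x),\bar A(x))\le2\gamma$ for all $x$. The implied constant is universal.
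\end{theorem}
\begin{proof}
Let $\lambda=\ln(\gamma/(2n\delta_0))$, which is at least $\frac12\ln(\gamma/(n\delta_0))$. Take $N=n+2r+\lceil en\max\{1/\kappa,\,r/\lambda\}\rceil$. In Lemma~\ref{lem:list} we then have $t\le\kappa$ and $tr\le\lambda$, so $\Risk_{\kappa,r}(A,x)\ge1-\gamma$. Apply Proposition~\ref{prop:K}. \qed
\end{proof}

The proof also yields a characterization without a logarithmic gap. Let $\epsilon=1$ and $\delta\le(\gamma/(2n))^2$, and take $\delta_0=\delta$. Then $r/\lambda\le18$, so every $(1,\delta)$-d.p.\ mechanism on $n$ records has risk at least $1-\gamma$ on databases of size $O(n+\log(1/\delta))$. Conversely, by Proposition~\ref{prop:K}, any mechanism with that risk on databases of size $N$ is reproduced within $2\gamma$ by a $(1,\delta)$-d.p.\ mechanism on the same $N$ records.

We close the section with two examples that show the limits of these results.

\begin{example}[The cost is optimal]
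We return to the survey. Let $\Val=\{0,\dots,k\}$ and $0<p<1$. For $v\in[k]$, let $D_v$ give probability $p$ to $v$ and $1-p$ to $0$, and let $v$ be the only acceptable answer. The mechanism of the introduction fails with probability at most $0.01$ on $n=O(1/p)$ records. It has $\Lind\le1$ and $L\le\log_2(k+1)$.

Let $K$ be $(\epsilon,\delta)$-d.p.\ on $N$ records, with failure probability at most $1/3$. Choose $v$ with $K(v|0,\dots,0)\le1/k$. Under $D_v$, with probability at least $5/6$ at most $6pN$ records are nonzero. Iterating the definition of privacy over these records gives
\[
\tfrac23\le\tfrac16+e^{6\epsilon pN}\,(1/k+\delta/\epsilon).
\]
For $\delta\le\epsilon^2/16$ and $k\ge1/\delta$ we obtain $N\ge\ln(1/\delta)/(12\epsilon p)=\Omega(n\log(1/\delta)/\epsilon)$, which matches Theorem~\ref{thm:equiv}(a). For $\delta=0$ we obtain $N\ge\ln(k/2)/(6\epsilon p)$, which matches Proposition~\ref{prop:pure}. Finally, Theorem~\ref{thm:equiv}(a) gives a $(1,\delta_0)$-d.p.\ solution on $n_0=O(\log(1/\delta_0)/p)$ records. So the factor in Theorem~\ref{thm:delta} is also optimal, for constant $\gamma$, small $\delta_0\ge\delta$ and $n_0\le\delta_0^{-1/3}$.
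\end{example}

\begin{example}[Min-entropy is needed]\label{ex:shannon}
Let $|\Val|=k^2$, let $D$ be uniform on an unknown set of $k$ values, and let the task be to output one of them. Publishing a uniformly random record solves it. This mechanism is $(0,1/n)$-d.p., and its Shannon leakage about an individual is at most $(2\log_2k)/n$. The latter is a hundredth of a bit when $k=2^{n/200}$.

Now choose the unknown set at random, and consider a $(1,\delta)$-d.p.\ mechanism on $N\le k$ records. It outputs the value of one of its records with probability at most $N(e/k+\delta)$, as one sees by resampling that record. It outputs another acceptable value with probability at most $k/(k^2-N)$. So it needs $N=\Omega(\min\{k,1/\delta\})$ records. Thus Shannon leakage cannot replace $\Lind$ in Theorem~\ref{thm:equiv}, and Theorem~\ref{thm:delta} does not extend to $\delta_0=1/n$.
\end{example}

\section{Application to utility}

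We now use the equivalence in both directions: first to explain the limits on the utility of private mechanisms, and then to construct a mechanism that nearly reaches them.

\subsection{Tracing attacks are complete}

A \emph{tracer} is a function $\tau:\Val^m\times\calz\to[m]$. In the \emph{tracing experiment} for $(D,\tau)$, we draw $X\sim D^m$, run $A$ on $n$ random participants $S$ from $X$, and accuse the individual $\tau(X,Z)$. The following theorem answers question (3). The attack it provides does not depend on the mechanism attacked.

\begin{theorem}\label{thm:trace}
Suppose that no $(\epsilon,\delta)$-d.p.\ mechanism on $N$ records solves a task with failure probability at most $\beta$. Let $1\le n\le m\le\gamma\epsilon N/(6\ln\frac2{\gamma\delta})$. There is a finitely supported distribution on pairs $(D,\tau)$, with $D$ in the task, such that every mechanism on $n$ records satisfies
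\[
\Pr[Z\notin G(D)]+\Pr[\tau(X,Z)\in S]>\beta-2\gamma .
\]
\end{theorem}
\begin{proof}
For a fixed pair $(D,\tau)$, let $u(A;D,\tau)$ be the left side. It is an affine function of the matrix $A$. Given $A$, the mechanism $K$ of Theorem~\ref{thm:main} fails with probability more than $\beta$ on some $D$. For this $D$ and the optimal tracer, Theorem~\ref{thm:main} gives $u(A;D,\tau)>\beta-2\gamma$.

The open sets $\{A: u(A;D,\tau)>\beta-2\gamma\}$ therefore cover the compact polytope of all mechanisms, and finitely many of them suffice. The minimum over $A$ of the maximum of $u$ over these finitely many pairs exceeds $\beta-2\gamma$. The minimax theorem gives the required distribution. \qed
\end{proof}

The attack gives back the lower bound. Take $m$ as large as allowed and $n=\lfloor\gamma m/4\rfloor$. By Lemma~\ref{lem:vuln}(b), a $(1,\gamma/n)$-d.p.\ mechanism on $n$ records is traced with probability at most $2\gamma$, so it fails with probability more than $\beta-4\gamma$. For constant $\gamma$, only a factor $O(\log(2/\delta)/\epsilon)$ is lost in the number of records.

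\subsection{Learning with one bit of leakage}

Let $\calc$ be a class of functions from a finite set $\calu$ to $\{0,1\}$. Records are labelled points, so $\Val=\calu\times\{0,1\}$. The task of \emph{learning $\calc$ with error $\alpha$} consists of the distributions $D$ whose labels are given by some member of $\calc$. An acceptable answer is any function $f:\calu\to\{0,1\}$ that mislabels a random record of $D$ with probability at most $\alpha$.

The \emph{Littlestone dimension} $\Ldim(W)$ of a class $W$ is the largest depth of a complete binary tree, with points at the inner nodes and the labels $0,1$ on the two edges below each of them, in which every branch agrees with some member of $W$ \cite{Littlestone}. We set $\Ldim(\emptyset)=-1$. The dimension is monotone and is at least the VC dimension. The definition also implies the following property.
\begin{itemize}
\item[$(*)$] If a nonempty class is split according to the label of one point, at least one of the two parts has smaller dimension.
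\end{itemize}
Private learning is possible, independently of $|\calu|$, exactly when this dimension is bounded \cite{ALMM,BLM}. We answer question (4) by showing that the cost is nearly linear in it.

\begin{theorem}\label{thm:learn}
Let $\Ldim(\calc)=d\ge1$ and $0<\alpha\le1/2$. The class $\calc$ can be learned with error $\alpha$ and failure probability $0.01$ by a mechanism with $\Lind\le1$ on $O(\frac d\alpha\log\frac d\alpha)$ records. Consequently it can be learned with error $\alpha$ and failure probability $0.04$ by an $(\epsilon,\delta)$-d.p.\ mechanism on
\[
O\Big(\frac d{\alpha\epsilon}\,\log\frac d\alpha\,\log\frac2\delta\Big)
\]
records.
\end{theorem}
The class of all functions on $d\ge2$ points needs $\Omega(d/\alpha)$ records even without privacy, for small $\alpha$ \cite{EHKV}. So the dependence on $d$ is optimal up to the logarithm.

For the proof we attach to each set of candidate hypotheses a few weighted representatives. Their total weight is bounded, and little of it is lost when the set grows.

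Let $\calh$ be the class of functions that agree, on every set of at most $d+1$ points, with some member of $\calc$. Then $\calc\subseteq\calh$. Also $\Ldim(\calh)=d$, because a branch of a tree of depth $d+1$ involves at most $d+1$ points. Fix an integer $B\ge2d$. We call $W\subseteq\calh$ \emph{closed} if for every function $g\notin W$ there is a set of at most $B$ points on which no member of $W$ agrees with $g$. The class $\calh$ is closed. Indeed, if $g\notin\calh$, then on some set of at most $d+1$ points no member of $\calc$ agrees with $g$, and hence no member of $\calh$ does.

For a partial labelling $\pi$ of $\calu$, let $\calh_\pi$ be the set of members of $\calh$ that extend it, and let $|\pi|$ be the number of labelled points. If $\calh_\pi\neq\emptyset$, define
\[
\nu(\pi)=2\,\Ldim(\calh_\pi)+|\pi| .
\]
Labelling one more point in a way that lowers the dimension lowers $\nu$ by at least $1$. The \emph{rank} $s(f)$ of $f\in\calh$ is the minimum of $\nu(\pi)$ over the partial labellings that $f$ extends. Fix a minimizer $\pi_f$. Since $\nu(\emptyset)=2d$, we have $0\le|\pi_f|\le s(f)\le2d$. We say that $f$ \emph{covers} $h\in\calh$ if $h\ne f$ and $h$ extends $\pi_f$.

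\begin{lemma}\label{lem:rank}
If $f$ covers $h$, then $s(h)\le s(f)-1$.
\end{lemma}
\begin{proof}
Let $y$ be a point with $h(y)\ne f(y)$. Adding $(y,f(y))$ to $\pi_f$ does not lower the dimension, because $\pi_f$ is a minimizer. By $(*)$, adding $(y,h(y))$ does. This gives a labelling that $h$ extends, with value at most $s(f)-1$. \qed
\end{proof}

Given $W\subseteq\calh$, go through its members in order of decreasing rank, and keep those that are not covered by a member already kept. Let $\Rep(W)$ be the result. Every member of $W$ extends $\pi_f$ for some $f\in\Rep(W)$. By Lemma~\ref{lem:rank}, no member of $\Rep(W)$ covers another. Fix $w\ge2B$, give $f$ the \emph{weight} $w^{s(f)}$, and let $\Phi(W)$ be the total weight of $\Rep(W)$. Put $\eta=(2B+1)/w$.

\begin{lemma}\label{lem:rep}
Let $W$ be closed and nonempty, and let $W\subseteq W'\subseteq\calh$. Then:
\begin{itemize}
\item[(a)] $1\le\Phi(W)\le2w^{2d}$;
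\item[(b)] the weight of $\Rep(W)\setminus\Rep(W')$ is at most $\eta\,\Phi(W')$. In particular $\Phi(W)\le(1+\eta)\Phi(W')$.
\end{itemize}
\end{lemma}
\begin{proof}
We first claim that for every function $g$ there is a set $Y$ of at most $B$ points on which at most one member of $\Rep(W)$ agrees with $g$. If $g\notin W$, this holds because $W$ is closed. If $g\in W$, then $g$ extends $\pi_f$ for some $f\in\Rep(W)$, and we let $Y$ be the domain of $\pi_f$. Any other member of $\Rep(W)$ that agreed with $g$ on $Y$ would be covered by $f$.

Now let $\calh_\pi\ne\emptyset$. By $(*)$ there is a function $g$ such that, for every point $y$, the members of $\calh_\pi$ that differ from $g$ at $y$ form a class of smaller dimension. Take the set $Y$ of the claim for this $g$. We obtain the following decomposition:
\begin{itemize}
\item[$(**)$] With at most one exception, the members of $\Rep(W)\cap\calh_\pi$ lie in at most $B$ nonempty classes $\calh_{\pi'}$, each with $\Ldim(\calh_{\pi'})<\Ldim(\calh_\pi)$ and $\nu(\pi')\le\nu(\pi)-1$.
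\end{itemize}
Let $a(\pi)$ be the weight of $\Rep(W)\cap\calh_\pi$. The exceptional member has rank at most $\nu(\pi)$. By induction on the dimension,
\begin{equation}\label{eq:kraft}
a(\pi)\le w^{\nu(\pi)}+B\cdot2w^{\nu(\pi)-1}\le2w^{\nu(\pi)} .
\end{equation}
The case $\pi=\emptyset$ gives the upper bound in (a). The lower bound holds because $\Rep(W)$ is nonempty and ranks are nonnegative.

For (b), fix $f\in\calh$ and apply $(**)$ to $\pi_f$. If $f$ covers the exceptional member, then that member has rank at most $s(f)-1$, by Lemma~\ref{lem:rank}. By (\ref{eq:kraft}), the members of $\Rep(W)$ covered by $f$ thus weigh at most
\[
w^{s(f)-1}+2B\,w^{s(f)-1}=\eta\,w^{s(f)} .
\]
Every member of $\Rep(W)\setminus\Rep(W')$ belongs to $W'$, so it is covered by some $f\in\Rep(W')$. Summing over these $f$ proves (b). \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:learn}]
Let $n=\lceil c\,\frac d\alpha\ln\frac d\alpha\rceil$ for a large universal constant $c$, and set
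\[
T=\lfloor\alpha n/2\rfloor,\qquad B=n,\qquad w=400(n+1)(2n+1).
\]
Then $(n+1)\eta=1/400$. For $c$ large enough we also have $B\ge2d$ and $T\ge400\ln(2w^{2d})$.

For a list of records $y$ and $0\le t\le T$, let $W_t(y)$ be the set of members of $\calh$ that mislabel at most $t$ records of $y$. This set is closed. For $g\notin\calh$ we use that $\calh$ is closed. For $g\in\calh\setminus W_t(y)$ we take the points of $t+1\le B$ records that $g$ mislabels.

Let $\mu_W$ be the distribution on $\Rep(W)$ proportional to the weights, and let it be the zero measure if $W$ is empty. Define
\[
Q(f|y)=\frac1T\sum_{t=0}^{T-1}\mu_{W_t(y)}(f),\qquad A(f|x)=\min_{i\in[n]}Q(f|x_{-i}),
\]
with the remaining probability on $\bot$. By Lemma~\ref{lem:loo}, $\Lind(A)\le1$.

Suppose that $x$ is labelled by a member of $\calc$. Then all the sets $W_t(x)$ are nonempty, and for $t<T$ and every $i$,
\[
W_t(x)\subseteq W_t(x_{-i})\subseteq W_{t+1}(x).
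\]
Write $\Phi_t=\Phi(W_t(x))$. By Lemma~\ref{lem:rep}(b), $\Phi(W_t(x_{-i}))\le(1+\eta)\Phi_{t+1}$. By the same lemma, the members of $\Rep(W_t(x))$ that are missing from $\Rep(W_t(x_{-i}))$ weigh at most $\eta(1+\eta)\Phi_{t+1}$. Discarding them for all $n$ values of $i$, we get
\[
\sum_f\min_i\mu_{W_t(x_{-i})}(f)\ \ge\ \frac{\Phi_t}{(1+\eta)\Phi_{t+1}}-n\eta .
\]
By the inequality of arithmetic and geometric means and Lemma~\ref{lem:rep}(a),
\[
\frac1T\sum_{t=0}^{T-1}\frac{\Phi_t}{\Phi_{t+1}}\ \ge\ \Big(\frac{\Phi_0}{\Phi_T}\Big)^{1/T}\ \ge\ 1-\frac{\ln(2w^{2d})}T\ \ge\ 1-\frac1{400}.
\]
A minimum of averages is at least the average of the minima. Hence $A(\bot|x)\le1/400+(n+1)\eta=0.005$.

Every answer other than $\bot$ lies in $W_T(x)$, so it is a member of $\calh$ that mislabels at most $\alpha n/2$ records. We use the following standard bound \cite{BEHW}: for a class of VC dimension at most $d$ and $n\ge c'\frac d\alpha\log\frac1\alpha$ independent records, with $c'$ universal, with probability at least $0.995$ every member whose error exceeds $\alpha$ mislabels more than $\alpha n/2$ of the records. It applies to $\calh$, so $A$ fails with probability at most $0.01$. The private learner is given by Theorem~\ref{thm:equiv}(a), with $b=1$ and $\gamma=0.01$. \qed
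\end{proof}

\section{Related work}

Bounds on the min-entropy leakage of differentially private mechanisms are due to Alvim et al.\ \cite{AACP} and to Barthe and K\"opf \cite{BK}. Cuff and Yu \cite{CY} studied the Shannon leakage about an individual, and showed that it implies approximate privacy for the same mechanism, with a value of $\delta$ that is in general much larger than $1/n$. Example~\ref{ex:shannon} shows that changing the mechanism cannot remedy this at linear cost.

The closest work on transformations is by Bun et al.\ \cite{BGH}. They proved that approximate privacy, replicability and perfect generalization are equivalent for statistical tasks, and deduced that an inverse polynomial $\delta$ can be made negligible. Their route through replicability roughly squares the number of records, and they showed that this loss is unavoidable for replicability. Blanc, Pires and Pitassi \cite{BPP} showed that every notion of privacy satisfying certain axioms is equivalent to differential privacy up to polynomial factors. As far as we know, Theorems~\ref{thm:equiv} and~\ref{thm:delta} are the first results of this kind with optimal overhead.

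The recursion (\ref{eq:rec}) is a form of Lipschitz extension over subsets of the database. Cummings and Durfee \cite{CD} used such a recursion for real-valued queries, and subsets of the database also underlie the black-box evaluators of \cite{LRSS,AAS}. Ghazi et al.\ \cite{GKKMMZ} obtained privacy from stability under all deletions of a few individuals, and established that stability by a union bound over the deleted sets. We apply the recursion to each column of the subsampled channel, and Lemmas~\ref{lem:tries} and~\ref{lem:list} take the place of the union bound.

Hiding the participants in a larger known sample is the device of Steinke and Zakynthinou \cite{SZ}. Lemma~\ref{lem:list} is a relative of the binomial bounds of Steinke, Nasr and Jagielski \cite{SNJ} on guessing many participants. Tracing has been a main source of lower bounds since Bun, Ullman and Vadhan \cite{BUV}; see \cite{LT} for a general framework and \cite{GLSUZ} for a recent account. Voitovych et al.\ \cite{VHADLR} showed, for stochastic convex optimization, that learners more accurate than the private ones must be traceable. Theorem~\ref{thm:trace} gives a statement of this type for every task, although it traces only one participant.

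Bun, Livni and Moran \cite{BLM} proved that Littlestone classes are privately learnable. Ghazi, Golowich, Kumar and Manurangsi \cite{GGKM} obtained the polynomial bound $\tilde O(d^6)$, and Lyu \cite{Lyu} improved it to $\tilde O(d^5)$. From these papers we take the nested classes of hypotheses with few errors, and the use of a slightly larger class of the same dimension. The function $g$ in $(**)$ is Littlestone's standard optimal predictor. The rank $s$ and the weighted representatives replace their decompositions into irreducible classes. Lemma~\ref{lem:rep} is inspired by the counting of minimal members of closed set families by Alon and Boppana \cite{AB}.

\section{Conclusion and future work}

We have shown that approximate differential privacy and bounded individual min-entropy leakage allow the same statistical tasks to be solved, with numbers of records that differ by at most a factor $O(\log(1/\delta)/\epsilon)$. Private mechanisms can therefore be designed by defeating a one-try attack, and their limits can always be demonstrated by exhibiting one. The first approach gave us a nearly optimal private learner for Littlestone classes.

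Several questions remain. Our transformation inspects all subsets of the database, and it would be useful to know for which mechanisms it can be made efficient. It reproduces the behaviour of a mechanism on a random subsample, so it does not cover queries whose answers are destroyed by subsampling. Finally, Theorem~\ref{thm:learn} is nearly optimal as a function of the Littlestone dimension alone, but it does not determine the cost of each class. By Theorem~\ref{thm:equiv}, that problem is now a question about mechanisms that leak one bit.

\end{document}
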